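\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\X}{\mathscr X}
\newcommand{\HH}{\mathscr H}
\newcommand{\TT}{\mathscr T}
\newcommand{\K}{\mathsf K}
\newcommand{\Q}{\mathsf Q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\title{No strong solutions for the critical fractional stochastic Burgers equation at large coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The stochastic Burgers equation with dissipation $(-\Delta)^{3/4}$ is scale invariant, so it lies just beyond the reach of regularity structures and paracontrolled distributions. Its energy solutions are unique in law at every coupling. We prove that at large coupling they are \emph{not determined by the noise}. On the real line we construct two energy solutions with the same initial data and the same noise that separate immediately, and we deduce that no strong solution exists. In particular, no pathwise theory can produce these solutions.

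As the coupling tends to infinity, the two solutions converge to KPZ fixed points that are independent given the initial data. The proof combines a comparison principle in the viscosity, which reaches general continuous initial data, with an induction on scales showing that the common noise is an irrelevant perturbation of two independent evolutions.
\end{abstract}
\maketitle

\section{Introduction}
The stochastic Burgers equation is the derivative of the KPZ equation, and it describes the fluctuations of many weakly nonlinear growth models \cite{HQ,Yang}. Replacing its Laplacian by $-(-\Delta)^\alpha$, and adjusting the noise so that white noise stays invariant, gives a family of singular SPDEs studied in \cite{GJ}. For $\alpha>3/4$ the nonlinearity is weak at small scales. In this range pathwise theories such as \cite{Hai} can be expected to apply, uniqueness in law was proved in \cite{GP20}, and Section 4 of \cite{Yang} outlines a theory for general continuous data; see also \cite{Ji}.

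We study the endpoint $\alpha=3/4$. With $\Lambda=(-\Delta)^{3/4}$ and $\xi$ a standard space-time white noise on $\R_{\ge0}\times\R$, the equation is
\begin{equation}\label{eq:SBE}
\partial_tu=-\nu\Lambda u+\tfrac14\nabla(u^2)+2\sqrt\nu\,\Lambda^{1/2}\xi .
\end{equation}
It is invariant under the KPZ scaling, so the parameter $\nu>0$ cannot be scaled away. In the normalization of \cite{Yang} the coupling constant is $\beta=1/(\sqrt8\,\nu)$. Large coupling thus means small $\nu$.

We use the notion of solution from \cite{GJ,GP18}. Fix an even $\rho\in C_c^\infty(\R)$ of integral one. Put $\rho^N=N\rho(N\cdot)$ and $F_N(u;\phi)=-\frac14\int\phi'\,(u*\rho^N)^2$. A continuous adapted process $u$ with values in tempered distributions is an \emph{energy solution} if the following hold.
\begin{itemize}
\item Each $u_t$ is a white noise with covariance $2\delta(x-y)$.
\item For Schwartz $\phi$, the integrals $\int_0^tF_N(u_s;\phi)ds$ converge in $L^2$ to a continuous process $A_t(\phi)$ of zero quadratic variation. Moreover
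\[
W_t(\phi)=u_t(\phi)-u_0(\phi)+\nu\int_0^tu_s(\Lambda\phi)ds-A_t(\phi)
\]
is a Brownian motion for the given filtration, with variance $4\nu t\langle\phi,\Lambda\phi\rangle$.
\item Each reversed process $u_{T-t}$ has the previous property in its own filtration, with $-F_N$ in place of $F_N$.
\end{itemize}
We call $W$ the \emph{noise} of $u$; it carries the same information as $\xi$. The solution is \emph{strong} if $u$ is a measurable function of $(u_0,W)$.

Energy solutions of \eqref{eq:SBE} are unique in law for every $\nu$. This is due to Gr\"afner, Perkowski and Popat \cite{GPP}, and we recall the argument in Appendix \ref{app:law}. One might expect these solutions to be strong, with only the technique for proving it missing. Our main result, Theorem \ref{thm:main}, shows that this is false for small $\nu$.

Non-uniqueness is known for stochastic heat equations with non-Lipschitz multiplicative noise \cite{MMP}. Here the noise is additive, the nonlinearity is a polynomial, and the law is unique. The critical Burgers equations in \cite{CMT,CKM} have Gaussian scaling limits, whereas \eqref{eq:SBE} keeps its nonlinearity at every scale. What we prove is an instance of the spontaneous stochasticity discussed in turbulence \cite{BMEG}: a vanishing perturbation at a vanishing scale leaves behind randomness of order one.

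\subsection{Strong coupling limit}
We approximate the antiderivative of \eqref{eq:SBE} by alternating its linear part with a KPZ equation of vanishing viscosity.

\begin{definition}\label{def:scheme}
Let $\X$ be the Banach space of continuous $h:\R\to\R$ with $h(x)=o(|x|)$, normed by $\|h\|=\sup_x|h(x)|/(1+|x|)$. Let $B$ be a two-sided Brownian motion with $\E B(x)^2=2|x|$.
\begin{itemize}
\item $\K^\eta_t$ is the Cole--Hopf solution map of $\partial_th=\eta\Delta h+\frac14(\nabla h)^2+2\sqrt\eta\,\tilde\xi$, where $\tilde\xi$ is a space-time white noise. It is centered so that $\E\K^\eta_tB(0)=0$.
\item Let $L_s$ have density $q_s$ and characteristic function $e^{-s|k|^{3/2}}$, and put $\kappa_s(x)=\E|x+L_s|-|x|\ge0$. Then $\Q_sh=q_s*h+\zeta$, where $\zeta$ is the continuous centered stationary Gaussian field with covariance $\kappa_{2s}$.
\end{itemize}
For $n\ge1$ put $\eta=n^{-1/3}$. A \emph{step} is the map $\Q_{\nu/n}\circ\K^\eta_{1/n}$, and it takes time $1/n$. We write $S^n_{s,t}$ for the composition of independent steps between times $s,t\in n^{-1}\mathbb Z$, and $S^n_t=S^n_{0,t}$. A second copy $S'^n$ uses the \emph{same} fields $\zeta$ and \emph{independent} noises $\tilde\xi$.
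\end{definition}

The field $\zeta$ has spectral density $2(1-e^{-2s|k|^{3/2}})/k^2$, so $\Q_{\nu t}$ solves the linear part of \eqref{eq:SBE} for heights. The fields $\zeta$ will become the noise $W$. The noise $\tilde\xi$ has vanishing strength and disappears from the limiting equation. The choice $\eta=n^{-1/3}$ gives an exact scaling relation:
\begin{equation}\label{eq:scaling}
\text{if $\ell=(m/n)^{2/3}$, then $h\mapsto\ell^{-1/2}h(\ell\,\cdot)$ conjugates $m$ steps of $S^n$ to $S^m_1$.}
\end{equation}

Let $\cL$ be the directed landscape \cite{DOV}, and let $\fh_th(y)=\sup_x(h(x)+\cL(x,0;y,t))$ be the KPZ fixed point \cite{MQR}.

\begin{theorem}\label{thm:FP}
Let $n\to\infty$ and $\nu\to0$ in any manner. If $t_n\to t\in(0,1]$ and $h_n\to h$ in $\X$, then $S^n_{t_n}h_n\to\fh_th$ in law in $\X$.
\end{theorem}

The proof traps the scheme between two KPZ equations, using that certain two-time expectations increase with the viscosity. Comparing transition probabilities after averaging over the height is an idea of Quastel and Sarkar \cite{QS}. Reaching general data by conditioning $B$ on a small ball is the method of \cite{Yang}.

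\subsection{Failure of pathwise uniqueness}
We now start both copies from the same Brownian motion.

\begin{theorem}\label{thm:main}
For each $\nu>0$, the pairs $(\nabla S^nB,\nabla S'^nB)$ have limit points in law as $n\to\infty$. Each limit point $(u,u')$ consists of two energy solutions of \eqref{eq:SBE} on one filtered space, with the same initial data and the same noise. For any choice of limit points, the following hold as $\nu\to0$.
\begin{itemize}
\item For each $t>0$, the triple $(u_0,u_t,u_t')$ converges in law to $(\nabla B,\nabla\fh_tB,\nabla\fh'_tB)$, where $\fh$ and $\fh'$ are built from independent directed landscapes.
\item We have $\sup_{t>0}\PP(u_t=u'_t)\to0$.
\end{itemize}
Consequently there is $\nu_0>0$ such that, for every $\nu\le\nu_0$, pathwise uniqueness fails for \eqref{eq:SBE} and no energy solution is strong.
\end{theorem}

In particular, for $\nu\le\nu_0$ no approximation built from $(u_0,\xi)$ alone can converge in probability to an energy solution.

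Here is the mechanism. Suppose the two copies have correlation at most $\delta$ at a small length scale $\ell$. A unit of time contains $\ell^{-3/2}$ time slabs of that scale, each producing height fluctuations of variance $\ell$. A slab correlates the copies only if their characteristics are within distance $\ell$ of each other. For nearly independent copies this has probability about $\ell$. So the correlation at scale one is about $\delta\ell^{1/2}$, plus a term quadratic in $\delta$, plus an error that vanishes with $\nu$. Weak correlation therefore passes from the cutoff to all larger scales.

This recursion is modeled on the construction of black noise by Tsirelson and Vershik \cite{TV}. The directed landscape is itself a black noise \cite{HP}, although we do not use that result. The rigorous version relies on the association inequalities of Pitt \cite{Pitt} and Newman \cite{New}, and on a two-sided barrier argument from \cite{BBS}.

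\subsection{Organization}
Section \ref{sec:FP} proves Theorem \ref{thm:FP}, and Section \ref{sec:main} deduces Theorem \ref{thm:main}. Section \ref{sec:questions} lists what remains open. The appendices state the facts we quote about the KPZ equation and the directed landscape, and recall uniqueness in law.

\section{Proof of Theorem \ref{thm:FP}}\label{sec:FP}
Throughout this section $\nu\le1$ and $t\le1$. There are three tasks.
\begin{itemize}
\item We record the order and convexity properties of the scheme.
\item We compare the stationary scheme with the KPZ equation from both sides.
\item We show that the scheme is Lipschitz on bounded subsets of $\X$, uniformly in $n$ and $\nu$.
\end{itemize}

\subsection{Properties of the scheme}
By Appendix \ref{app:KPZ}, the maps $\K$ and $\Q$ act on all continuous $h$ with $\|h\|<\infty$, and they preserve $\X$.

\begin{lemma}\label{lem:props}
Let $S$ be a composition of independent maps $\K$ and $\Q$, with total KPZ time $t$.
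\begin{enumerate}
\item[(a)] $S$ is increasing and $S(h+c)=Sh+c$ for constants $c$. The map $h\mapsto Sh(x)$ is convex, and its derivative is a probability measure $p^x_h$.
\item[(b)] If $a,b:\R\to\R$ are nondecreasing, then $S(h+a)-Sh$ is nondecreasing, and
\[
S(h+a+b)+Sh\ge S(h+a)+S(h+b).
\]
\item[(c)] $SB-SB(0)$ has the law of $B$. As processes in $x$, $S(B+\theta\,\cdot)(x)$ has the law of $SB(x+\theta t/2)+\theta x+\theta^2t/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
All statements are immediate for $\Q$. For $\K$, part (a) follows from the formula \eqref{eq:CH}, and (c) is stationarity and shear invariance. The first claim in (b) follows from total positivity of the kernel in \eqref{eq:CH}. The second is Chebyshev's inequality for the nondecreasing functions $e^{a/4\eta}$ and $e^{b/4\eta}$ under $p^x_h$.

Composition clearly preserves (a), (c) and the first claim in (b). For the second claim, put $a'=S_1(h+a)-S_1h$ and $b'=S_1(h+b)-S_1h$. These are nondecreasing, and $S_2S_1(h+a+b)\ge S_2(S_1h+a'+b')$. Now apply (b) to $S_2$.
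\end{proof}

\subsection{Comparison with the KPZ equation}
Call $F:\X\to\R$ a \emph{height functional} if it is continuous, increasing, of polynomial growth, and $F(h+c)=F(h)+c$. It is \emph{finite} if it depends on finitely many values of $h$. Every height functional is a pointwise limit of finite ones with a common polynomial bound: compose it with linear interpolation on a growing grid, extended by constants. We call this \emph{grid approximation}.

Given height functionals $F,G$ and a convex $\Phi$ with bounded $\Phi'$ and $\Phi''$, put
\[
\cE(S)=\E\,\Phi\big(F(SB)-G(B)\big).
\]

\begin{lemma}\label{lem:visc}
If $\eta\le\eta'$, then $\cE(\K^\eta_t)\le\cE(\K^{\eta'}_t)$.
\end{lemma}
\begin{proof}
We may assume $F,G$ are finite. By (K2) in Appendix \ref{app:KPZ}, it suffices to prove monotonicity in $\eta$ for the stationary exclusion height function described there. We may work on a finite ring and then let its size tend to infinity.

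The generator depends on $\eta$ only through the term $\eta\varepsilon^{-2}\sum_x(f(h^x)-f(h))$, where $h^x$ is $h$ with the corner at $x$ flipped, if there is one. Apply Duhamel's formula, and at time $s$ represent the future by the forward process and the past by the reversed process. Both preserve the order of heights under the usual coupling. So the $\eta$-derivative is a positive multiple of an average of terms $\E\sum_x[\Phi(\tilde F^x-\tilde G)-\Phi(\tilde F-\tilde G)]$. Here $\tilde F,\tilde G$ are increasing functionals of the configuration at time $s$, and a superscript denotes evaluation at $h^x$.

The stationary measure is invariant under flips, so this term equals
\[
\tfrac12\E\sum_x\big[\Phi(\tilde F^x-\tilde G)+\Phi(\tilde F-\tilde G^x)-\Phi(\tilde F-\tilde G)-\Phi(\tilde F^x-\tilde G^x)\big].
\]
Each bracket is nonnegative, because $\Phi$ is convex and $\tilde F^x-\tilde F$ and $\tilde G^x-\tilde G$ have the same sign.
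\end{proof}

\begin{lemma}\label{lem:sandwich}
Let $F,G$ be finite and let $\eta=n^{-1/3}\le\eta'\le1$. Then
\[
\cE(\K_t^\eta)\le\cE(S^n_t)\le\cE(\K^{\eta'}_t)+C(\eta',G)\|\Phi''\|_\infty\,\nu .
\]
\end{lemma}
\begin{proof}
We first estimate the effect of one map $\Q_s$. The pairs $(B,B)$ and $(B,\Q_sB)$ are centered Gaussian. They have the same increment variances within each component, while
\[
\E(\Q_sB(x)-B(y))^2-\E(B(x)-B(y))^2=2\kappa_s(x-y).
\]
Let $\tilde F,\tilde G$ be finite height functionals, mollified if necessary. The function $\Phi(\tilde F(h')-\tilde G(h))$ is unchanged when one constant is added to both $h$ and $h'$. Gaussian interpolation, as in the Sudakov--Fernique inequality, therefore gives
\[
\E\Phi(\tilde F(\Q_sB)-\tilde G(B))-\E\Phi(\tilde F(B)-\tilde G(B))=\int_0^1\E\Big[\Phi''\sum_{x,y}\partial_x\tilde F\,\partial_y\tilde G\,\kappa_s(x-y)\Big]dr .
\]
Both gradients are probability vectors, and the argument of $\tilde G$ has the law of $B$ for each $r$.

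We apply this, through grid approximation, with an arbitrary height functional $\tilde F$ and with $\tilde G=G\circ\hat\K^{\eta'}_\tau$. Here $\hat\K$ is an independent copy of the reversed flow from (K2). The gradient of $\tilde G$ is then a convex combination of finitely many polymer densities $p$. We have
\[
\kappa_s(x)=2\E(L_s-|x|)_+\le Cs|x|^{-1/2},\qquad
\sup_x\int|x-y|^{-1/2}p(y)\,dy\le C\|p\|_{L^3}^{3/4},
\]
and $\E\|p\|_{L^3}^3\le C(\eta')/\tau$ by \eqref{eq:density}. Hence the difference above lies in the interval
\begin{equation}\label{eq:kick}
\big[\,0,\ C(\eta',G)\|\Phi''\|_\infty\,s\,\tau^{-1/4}\,\big].
\end{equation}

Now modify the steps of $S^n_t$ in chronological order. At step $k$, the earlier steps have already become $\K^{\eta'}_{(k-1)/n}$. By time reversal we absorb them into $G$, and we absorb the later steps into $F$. Replacing $\K^\eta_{1/n}$ by $\K^{\eta'}_{1/n}$ increases $\cE$, by Lemma \ref{lem:visc}. Deleting $\Q_{\nu/n}$ then decreases $\cE$ by an amount in \eqref{eq:kick}, with $s=\nu/n$ and $\tau=k/n$. Summing over $k$ gives the upper bound. The same procedure with $\eta'=\eta$ gives the lower bound.
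\end{proof}

Take $F(h)=G(h)=h(0)$ and $\eta'=1$, and let $\Phi(z)$ increase to $z^2$ with $\Phi''\le2$. Lemmas \ref{lem:visc} and \ref{lem:sandwich} give, uniformly in $n$ and $\nu,\eta,t\le1$,
\begin{equation}\label{eq:var}
\E|S^n_tB(0)|^2+\E|\K^\eta_tB(0)|^2\le C .
\end{equation}

\subsection{Estimate for general data}
\begin{lemma}\label{lem:lip}
For each $R$, the Lipschitz constant of $S^n_t$ on $\{\|h\|\le R\}$ is tight, uniformly in $n$, $\nu$ and $t$.
\end{lemma}
\begin{proof}
Write $S=S^n_t$ and $w(x)=1+|x|$. If $\|h\|,\|\tilde h\|\le R$ and $\|h-\tilde h\|\le\epsilon\le1$, then monotonicity and convexity give
\[
S\tilde h-Sh\le\epsilon\,[S(h+w)-Sh]\le\epsilon\,[S((R+1)w)-S(-Rw)] .
\]
So it suffices to show that $\|S(\pm Rw)\|$ is tight for every $R$. By \eqref{eq:var} and Lemma \ref{lem:props}(c), $\|S(B+\theta\,\cdot)\|$ is tight for each $\theta$. Convexity gives $S(-Rw)\ge2SB-S(2B+Rw)$, so we need only an upper bound on $S(Rw)$. We have $Rw\le B+C_B+2R|x|$ with $C_B<\infty$. By convexity and reflection symmetry, it remains to bound
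\[
D=S(B+\theta x_+)-SB,\qquad\theta=4R .
\]

Put $D^\theta=S(B+\theta x)-SB$. By Lemma \ref{lem:props}(b), both $D$ and $D^\theta-D$ are nondecreasing. Thus $|D(x)-D(0)|\le|D^\theta(x)-D^\theta(0)|$. The same lemma with $a=\theta x_+$ and $b=-\theta x_-$, followed by convexity, gives
\[
0\le D(0)\le D^\theta(0)+SB(0)-S(B-\theta x_-)(0)\le D^\theta(0)+\theta\int|x|\,p^0_B(dx).
\]

To bound the last integral we use the standard relation between characteristics and height variance; cf.\ \cite{BQS}. The field $J=SB-B$ is stationary in space, and $J(y)-J(0)+B(y)$ has the same variance as $B(y)$. For $y>0$, Gaussian integration by parts therefore gives
\[
\Var(J(y)-J(0))=-2\Cov(J(y)-J(0),B(y))=4\,\E\int(|x|\wedge y)\,p^0_B(dx).
\]
Hence $\E\int|x|\,p^0_B(dx)\le\Var J(0)\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:FP}}
By \eqref{eq:var} and stationarity, the pairs $(B,S^n_{t_n}B)$ are tight in $\X^2$. Let $(h_0,h_t)$ be a limit point. In Lemma \ref{lem:sandwich}, first pass to the limit and then let $\eta'\to0$. By (K3) and \eqref{eq:var}, $\E\Phi(F(h_t)-G(h_0))$ has the same value as for the pair $(B,\fh_tB)$. By approximation this also holds for $\Phi(z)=z_+$.

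These numbers determine the law of $(h_0,h_t)$. Indeed, let $\mu$ be the distribution of $(h_0+c,h_t+c)$ when $c$ is sampled from Lebesgue measure. Take $F(h)=\max_i(h(x_i)-a_i)$ and $G(h)=\max_j(h(y_j)-b_j)$. Then
\[
\E(F(h_t)-G(h_0))_+=\mu\big(h_0(y_j)\le b_j\text{ for all }j,\ h_t(x_i)>a_i\text{ for some }i\big).
\]
Inclusion--exclusion in the $b_j$ gives the same measure with $(h_0(y_j))_j$ confined to a bounded box. The box itself has known finite measure, so $\mu$ is determined. Thus $(B,S^n_{t_n}B)\to(B,\fh_tB)$ in law.

Finally, assume $h(0)=0$, as we may. The event $\|B-h\|<\epsilon$ has positive probability, and it is a continuity set for all but countably many $\epsilon$. The convergence just proved persists after conditioning on it. On this event, Lemma \ref{lem:lip} bounds $\|S^n_{t_n}B-S^n_{t_n}h_n\|$ by $\epsilon+o(1)$ times a tight random variable independent of $B$. The map $\fh_t$ is continuous on $\X$ by \eqref{eq:shape}. Letting $\epsilon\to0$ finishes the proof. \qed

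\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We use the following notation, in which $R$ is a large parameter.
\begin{itemize}
\item $\chi(z)=\max(-R^2,\min(z,R^2))$.
\item $\HH$ is the set of $h$ with $h(0)=0$ and $|h(x)-h(y)|\le R|x-y|^{1/2}$. It is compact in $\X$. It is invariant under recentering at any point and under the rescaling in \eqref{eq:scaling}.
\item $\TT$ is the set of $\varphi:\R\to[-\infty,0]$ that have supremum $0$ and equal $-\infty$ off $[0,1]$. We put $Y_\varphi(h)=\chi(\sup(h+\varphi))$. These functions are increasing, uniformly bounded and uniformly Lipschitz on $\X$.
\item $\delta(n)=\sup\big\{\Cov\big(Y_\varphi(S^n_1h),Y_\varphi(S'^n_1h)\big):h\in\HH,\ \varphi\in\TT\big\}$.
\end{itemize}
Given the fields $\zeta$, the two copies are independent and identically distributed. So the covariance in $\delta(n)$ is the variance of a conditional expectation. By Cauchy--Schwarz and translation invariance, $\delta(n)$ also bounds the covariance when the copies use different $h$ and $\varphi$, centered at different points.

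Theorem \ref{thm:main} follows from three lemmas, the last of which is the heart of the paper.

\begin{lemma}\label{lem:assoc}
Let $(V_i)$ and $(V'_j)$ be finitely many bounded, continuous, increasing functions of the output of the first and second copy, respectively, from deterministic data. Let $f$ be $a_i$-Lipschitz in its $i$-th variable, and let $f'$ be $a_j'$-Lipschitz in its $j$-th variable. Then
\[
|\Cov(f(V),f'(V'))|\le\sum_{i,j}a_ia'_j\Cov(V_i,V'_j).
\]
Moreover, $\Cov(V_i,V_j')$ is nonnegative, and it can only increase if the two copies also share $\tilde\xi$.
\end{lemma}

\begin{lemma}\label{lem:energy}
Fix $\nu$. The pairs $(\nabla S^nB,\nabla S'^nB)$ are tight, and each limit point is a pair of energy solutions on one filtered space with the same initial data and noise.
\end{lemma}

\begin{lemma}\label{lem:decor}
For every large $R$ there is $\nu_R>0$ such that $\delta(n)\le1/R$ for all $n\ge1$ and $\nu\le\nu_R$.
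\end{lemma}

Assume these lemmas, and let $n\to\infty$ and $\nu\to0$. Take $h$ globally H\"older with exponent $1/2$, so that $h-h(0)\in\HH$ for all large $R$. Let $f,f'$ be bounded Lipschitz functions of finitely many values. Apply Lemmas \ref{lem:assoc} and \ref{lem:decor} to the variables $\chi(S^n_1h(x)-h(x))$, and then let $R\to\infty$. This gives $\Cov(f(S_1^nh),f'(S_1'^nh))\to0$.

Such $h$ are dense in $\X$. So Lemma \ref{lem:lip} and Theorem \ref{thm:FP} give
\begin{equation}\label{eq:indep}
(S^n_1h,S'^n_1h)\to(\fh_1h,\fh_1'h)\quad\text{in law, for every }h\in\X .
\end{equation}
The same then holds, jointly with $B$, for $h=B$.

By \eqref{eq:scaling}, the triple $(u_0,u_t,u'_t)$ is, after rescaling, a limit point of $(\nabla B,\nabla S^m_1B,\nabla S'^m_1B)$ as $m\to\infty$. This proves the first bullet point. Given $B$, the variables $\fh_1B(1)-\fh_1B(0)$ and $\fh'_1B(1)-\fh'_1B(0)$ are independent and have no atoms \cite{SV}. So the closed set $\{\nabla h=\nabla h'\}$ is null for the limit law. This proves the second bullet point, and with it the failure of pathwise uniqueness.

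Finally, $W$ is a function of the path $u$, so uniqueness in law determines the law of $(u,W)$. If one energy solution were strong, then $u$ and $u'$ would be the same function of $(u_0,W)$. This contradicts the second bullet point when $\nu$ is small. \qed

\begin{proof}[Proof of Lemma \ref{lem:assoc}]
The scheme is increasing in the fields $\zeta$. These have nonnegative covariance, so they are associated \cite{Pitt}. Conditioning on them shows that increasing functions of the two copies are nonnegatively correlated. Following \cite{New}, apply this to $\sum_ia_iV_i\pm f(V)$ and $\sum_ja'_jV'_j\pm f'(V')$, and add the resulting inequalities in pairs. Sharing $\tilde\xi$ adds the expected conditional covariance given the fields $\zeta$, which is nonnegative by (K4).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Extend $u=\nabla S^nB$ to continuous time. It solves the Burgers equation with viscosity $\eta$, except for jumps $\Q_{\nu/n}$ at the times $k/n$, and it is white noise at every time. For Schwartz $\phi$,
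\begin{equation}\label{eq:decomp}
u_t(\phi)=u_0(\phi)+\sum_{k\le nt}u_{(k/n)-}(q_{\nu/n}*\phi-\phi)-\sum_{k\le nt}\zeta_k(\phi')+A^n_t(\phi)+o(1).
\end{equation}
Here $A^n$ is the nonlinear drift of the Burgers equations. The $o(1)$ collects their viscosity and noise terms, which vanish with $\eta$. We have $n(q_{\nu/n}*\phi-\phi)\to-\nu\Lambda\phi$ in $L^2$. The second sum is common to both copies, has increments independent of their joint past, and converges to the required Brownian motion.

Write $F_N=F_N(\cdot\,;\phi)$, which lies in the second Wiener chaos. We claim that
\begin{equation}\label{eq:BG}
\limsup_{n\to\infty}\E\sup_{t\le T}\Big|A^n_t(\phi)-\int_0^tF_N(u_s)ds\Big|^2\le CTN^{-1/2},
\end{equation}
where $C$ depends on $\nu$ and $\phi$. Put $N'=n^{2/5}$ and $F=F_{N'}-F_N$.

\emph{Frequencies above $N'$.} For $N''>N'$, the It\^o trick (K5) writes the integral of $F_{N''}-F_{N'}$ over each KPZ step as a forward plus a backward martingale increment. There are no boundary terms, so we can sum over the steps. By Doob's inequality, the mean square error in replacing $A^n$ by $\int F_{N'}$ is at most $CT/(\eta N')$, which tends to $0$.

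\emph{Frequencies between $N$ and $N'$.} Let $P$ be the transition operator of a jump. It is self-adjoint, and it multiplies second chaos kernels by $\exp(-\nu(|k_1|^{3/2}+|k_2|^{3/2})/n)$. Put $G=(1-P)^{-1}F$. If $u^-$ and $u^+$ are the states before and after a jump, then
\[
F(u^-)+F(u^+)=[G(u^+)-PG(u^-)]+[G(u^-)-PG(u^+)].
\]
These brackets are a forward and a backward martingale increment, each of variance at most $2\E[FG]$. The kernel of $F$ is bounded by $C|\widehat{\phi'}(k_1+k_2)|\min(1,|k|/N)$, and $\E F^2\le CN'$. Hence $n^{-1}\E[FG]\le C(N^{-1/2}+N'/n)$. So the sums $\frac1{2n}\sum(F(u^-)+F(u^+))$ obey the bound \eqref{eq:BG}.

\emph{Time discretization.} To compare these sums with $\int F$, it suffices to show that $F_{N'}$ and $F_N$ change by $o(1)$ in $L^2$ during one KPZ step. Rescale so that $n=\eta=1$. Then $N'$ becomes $M=N'n^{-2/3}\le1$, and $\|\phi'\|_{L^2}^2$ gains a factor $n^{2/3}$. For $r\le1$ put
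\[
v=(u_r-u_0)*\rho^M=(\rho^M)'*(h_r-h_0).
\]
Let $D_z$ be the Malliavin derivative in $\tilde\xi$ at $z=(s,y)$, or in the initial white noise at $z=y$. For $h_r(x)-h_0(x)$, these derivatives are constant multiples of the polymer density and of its tail probability. So \eqref{eq:density} gives $\|D_zv(x)\|_4\le CM^2e^{-M|x-y|}$, and the Poincar\'e inequality gives $\|v(x)\|_4\le CM^{3/2}$.

The change in $(u*\rho^M)^2$ is $V=v\,(2u_0*\rho^M+v)$, and thus $\|D_zV(x)\|_2\le CM^{5/2}e^{-M|x-y|}$. The Poincar\'e inequality now bounds $\E|\int\phi'V|^2$ by $CM^3n^{2/3}=CN'^3n^{-4/3}$, which tends to $0$. The same bound applies to $F_N$. This proves \eqref{eq:BG}.

By \eqref{eq:decomp}, \eqref{eq:BG} and Mitoma's criterion, the pair is tight in the Skorokhod space, and its limit points are continuous. Their drift $A$ is the $L^2$ limit of $\int F_N$. Use $\E F_N^2\le CN$ and take $N=|t-s|^{-2/3}$ in \eqref{eq:BG}. This gives $\E|A_t-A_s|^2\le C|t-s|^{4/3}$, so $A$ has zero quadratic variation. Finally, the time reversal of $-u$ is built from the same maps in the opposite order, so the same argument applies to it.
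\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:decor}]
Put
\[
\ell_0=R^{-200},\qquad\ell_1=\ell_0^{20},\qquad\delta=\ell_1^{10}.
\]
We show that $\delta(n)\le\delta$ for all $n$ when $\nu$ is small. Suppose not. Take a sequence $\nu\to0$, and for each $\nu$ let $n$ be the first integer with $\delta(n)>\delta$.

For fixed $n$, as $\nu\to0$ the scheme converges in probability to the KPZ flow, uniformly on $\HH$. That flow is independent of the fields $\zeta$, so $\delta(n)\to0$. Hence $n\to\infty$ along our sequence. We will derive a contradiction by showing that $\limsup\delta(n)\le\delta/2$.

Call a quantity \emph{negligible} if its $\limsup$ along the sequence is $O(R^{-k})$ for every $k$, uniformly in $h\in\HH$ and $\varphi\in\TT$. A sum of polynomially many negligible terms is negligible. The convergence in Theorem \ref{thm:FP} is automatically uniform on compact subsets of $\X$. So estimates on the KPZ fixed point that are stable under small perturbations in $\X$ hold for the scheme, up to negligible errors.

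Choose times $0=t_0<\dots<t_K=1$ in $n^{-1}\mathbb Z$, with the following lengths. Slab $k$ is $[t_{k-1},t_k]$, and its length scale is $\ell=(t_k-t_{k-1})^{2/3}$. The first and last slabs have $\ell\in[\ell_0,2\ell_0]$. All others, which we call \emph{middle} slabs, have $\ell\in[\ell_1,2\ell_1]$. By \eqref{eq:scaling}, each slab is a rescaled copy of $S^m_1$ with $m<n$ and $m\to\infty$. In particular $\delta(m)\le\delta$.

Fix $h\in\HH$, and put $h_k=S^n_{t_k}h$ and $h'_k=S'^n_{t_k}h$.

\smallskip\emph{Step 1: regularity and locality.} By \eqref{eq:shape}, outside an event of negligible probability,
\begin{equation}\label{eq:growth}
|h_k(x)-h(x)|\le R^{3/2}+|x|\quad\text{for all $k$ and $x$.}
\end{equation}
Fix a slab $k$ and write $g=h_{k-1}$. For integers $i$ with $|i\ell|\le R$, put
\[
I_i=[i\ell,(i+1)\ell],\qquad g_i(x)=\ell^{-1/2}\big(g(i\ell+\ell x)-g(i\ell)\big).
\]
We claim that, outside an event of negligible probability, $|g_i(x)|\le R(1+|x|)$ for all $x$, and there is $\tilde g_i\in\HH$ within $3e^{-R}$ of $g_i$ on $[-R^2,R^2]$.

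For $k=1$ we have $g_i\in\HH$. For $k\ge2$, Lemma \ref{lem:horizon} traps the increments of the limit of $g$ on $[-R^2,R^2]$ between those of Brownian motions with drifts $\pm R^3/t_{k-1}$. After rescaling, these drifts are at most $1/R$. With \eqref{eq:growth} this gives the growth bound. The Brownian modulus of continuity gives $|g_i(x)-g_i(y)|\le R|x-y|^{1/2}+e^{-R}$ on $[-R^2,R^2]$. Take $\tilde g_i(x)=\inf_{|y|\le R^2}(g_i(y)+R|x-y|^{1/2})$, minus its value at $0$.

We also need locality. Let $f,\tilde f$ range over a compact subset of $\X$. Suppose both are bounded by $R(1+|x|)$ and they differ by at most $3e^{-R}$ on $[-R^2,R^2]$. Then
\begin{equation}\label{eq:local}
\|Y_\varphi(S^m_1f)-Y_\varphi(S^m_1\tilde f)\|_2\ \text{ is negligible.}
\end{equation}
Indeed, the difference is at most $Y_\varphi(S_1^m(f\vee\tilde f))-Y_\varphi(S_1^m(f\wedge\tilde f))$ in absolute value. The mean of this bound converges to its value for $\fh_1$. That value is negligible, because by \eqref{eq:shape} the relevant maximizers lie in $[-R^2,R^2]$ outside an event of negligible probability.

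\smallskip\emph{Step 2: the contribution of one slab.} Fix $j\le K$ and $\varphi\in\TT$. Put $\bar Y_k(\psi)=\E\,Y_\varphi(S^n_{t_k,t_j}\psi)$. Both $\bar Y_k(h_k)$ and $\bar Y_k(h_k')$ are martingales for the joint filtration, so
\[
\Cov(Y_\varphi(h_j),Y_\varphi(h'_j))=\sum_{k\le j}\E\Cov_k\big(\bar Y_k(h_k),\bar Y_k(h'_k)\big).
\]
Here $\Cov_k$ is the covariance over the noises in slab $k$, with $g=h_{k-1}$ and $g'=h'_{k-1}$ frozen.

Let $\hat h(x)=\sup_y(\cL(x,t_k;y,t_j)+\varphi(y))$ for an independent landscape, with $\hat h=\varphi$ if $k=j$. Let $\hat h'$ be an independent copy of $\hat h$. By Theorem \ref{thm:FP} and tightness of $h_k$, we may replace $\bar Y_k(h_k)$ by $\E_{\hat h}\chi(\sup(h_k+\hat h))$ at a negligible cost. We do the same for the second copy with $\hat h'$, and we freeze $\hat h$ and $\hat h'$ as well.

By \eqref{eq:growth} and \eqref{eq:shape}, the suprema of $h_k+\hat h$ and $g+\hat h$ are attained in $|x|\le R-1$, outside an event of negligible probability. Discard the indices $i$ for which $\hat h=-\infty$ on $I_i$, and put
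\[
c_i=g(i\ell)+\sup_{I_i}\hat h,\qquad V_i=\chi\Big(\ell^{-1/2}\big[\sup_{I_i}(h_k+\hat h)-c_i\big]\Big).
\]
In the units of the slab, $V_i=Y_{\varphi_i}(S^m_1g_i)$ for some $\varphi_i\in\TT$, with the flow translated by $i$. By Step 1 and \eqref{eq:shape}, the argument of $\chi$ is $O(R^{4/3})$ outside an event of negligible probability. Up to a negligible error we therefore have
\[
\chi\big(\sup(h_k+\hat h)\big)=\chi\big(\max_i(c_i+\sqrt\ell\,V_i)\big).
\]
Call $i$ a \emph{contender} if $c_i\ge\max c-2R^2\sqrt\ell$, and let $w_i$ be the indicator of this event. The right side above is $\sqrt\ell\,w_i$-Lipschitz in $V_i$. Lemma \ref{lem:assoc} thus bounds the covariance by $\ell\sum_{i,i'}w_iw'_{i'}\Cov_k(V_i,V'_{i'})$.

By \eqref{eq:local} we may replace $g_i$ and $g'_{i'}$ by $\tilde g_i,\tilde g'_{i'}\in\HH$. After this replacement, every covariance is at most $\delta(m)\le\delta$.

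If $|i-i'|\ge R^3$, the covariance is negligible. To see this, use \eqref{eq:local} again to replace both initial data by one function. This function agrees with the appropriate translates of $\tilde g_i$ and $\tilde g'_{i'}$ within distance $R^2$ of $i$ and $i'$, and it decreases linearly in absolute value to $0$ over the adjacent unit intervals. By Lemma \ref{lem:assoc} we may then let the copies share $\tilde\xi$. The result is a covariance for a single solution. It converges to a covariance for $\fh_1$, which is negligible by \eqref{eq:shape} and Lemma \ref{lem:mixing}. We conclude that
\begin{equation}\label{eq:slab}
\Cov(Y_\varphi(h_j),Y_\varphi(h'_j))\le\delta\sum_{k\le j}\ell\sum_{|i-i'|<R^3}\E[w_iw'_{i'}]+\text{negligible}.
\end{equation}

\emph{Step 3: a crude bound.} Bound $w_iw'_{i'}$ by $1$ in \eqref{eq:slab}, and take $\varphi$ finite only at $0$. After recentering, this gives for all $j$ and $x$
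\begin{equation}\label{eq:crude}
\Cov\big(\chi(h_j(x)-h(x)),\chi(h_j'(x)-h(x))\big)\le\ell_1^{-3}\delta
\end{equation}
far along the sequence. From now on $j=K$.

\smallskip\emph{Step 4: middle slabs.} We first decouple the two copies. Let $\omega$ be nonnegative and $1$-Lipschitz, equal to $1$ on $[0,2R^2]$ and to $0$ on $[3R^2,\infty)$, with $\omega\le1$. In the definition of the numbers $c_a$, replace $g(a\ell)$ by $h(a\ell)+v_a$, where $v_a=\chi(g(a\ell)-h(a\ell))$. By \eqref{eq:growth} this changes nothing outside an event of negligible probability. Then $w_i$ is at most
\[
\tilde w_i=\omega\big(\ell^{-1/2}(\max c-c_i)\big),
\]
which is $\ell^{-1/2}$-Lipschitz in each of the at most $3R/\ell$ variables $v_a$. Lemma \ref{lem:assoc}, Cauchy--Schwarz and \eqref{eq:crude} give
\begin{equation}\label{eq:decouple}
\E[\tilde w_i\tilde w'_{i'}]\le\E\tilde w_i\,\E\tilde w_{i'}+\ell_1^{-7}\delta .
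\end{equation}

To bound $\E\tilde w_i$ we pass to the limit. There $g$ and $\hat h$ are independent KPZ fixed points, each run for time at least $\ell_0^{3/2}$. Apply Lemma \ref{lem:horizon} to both. We obtain independent pairs $B^\pm$ and $\hat B^\pm$, with drifts at most $\theta=R^3\ell_0^{-3/2}$ in absolute value. In particular, outside an event of negligible probability, $g$ and $\hat h$ oscillate by at most $R\sqrt\ell$ on each $I_a$.

Put $x=i\ell$ and $b=5R^2\sqrt\ell$. If $\tilde w_i>0$, it follows that $g+\hat h$ never exceeds its value at $x$ by more than $b$. By the comparison of increments, the same is true of $B^-+\hat B^-$ on $[x,x+1]$, and of $B^++\hat B^+$ on $[x-1,x]$. These two events are independent. By the formula for the maximum of Brownian motion with drift, each has probability at most $Cb\theta$. Therefore
\[
\E\tilde w_i\le CR^{10}\ell_0^{-3}\ell+\text{negligible}.
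\]
There are at most $\ell_1^{-3/2}$ middle slabs, each with at most $CR^4/\ell$ pairs $(i,i')$. By \eqref{eq:decouple}, their total contribution to \eqref{eq:slab} is at most
\begin{equation}\label{eq:middle}
C\delta R^4\ell_1^{-3/2}\big(R^{20}\ell_0^{-6}\ell_1^2+\ell_1^{-7}\delta\big)=C\delta\big(R^{24}\ell_0^4+R^4\ell_1^{3/2}\big).
\end{equation}

\emph{Step 5: the first and last slabs.} Here one of $g,\hat h$ is deterministic. In the limit, the other is a KPZ fixed point run for time at least $1/2$; call it $f$. We show that only a small fraction of the indices are contenders.

Let $r=|i-i'|\ell>0$. If $i$ and $i'$ are both contenders, then $f(i\ell)-f(i'\ell)$ is within $CR^2\sqrt\ell$ of a deterministic number, outside an event of negligible probability. By Lemma \ref{lem:horizon}, this increment differs from a Gaussian of variance $2r$ by at most a nonnegative variable of mean $CR^3r$. Splitting according to whether that variable exceeds $r^{3/4}$, we get
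\[
\E[w_iw_{i'}]\le CR^3r^{1/4}+CR^2|i-i'|^{-1/2}+\text{negligible}.
\]
Average this over a block of $\lceil\ell^{-1/2}\rceil$ consecutive indices. The fraction of contenders in the block then has second moment at most $CR^3\ell^{1/8}$. Summing over blocks gives $\sum_i\E w_i\le CR^{5/2}\ell^{-15/16}$. Using $w'_{i'}\le1$, these two slabs contribute at most
\begin{equation}\label{eq:ends}
C\delta R^6\ell_0^{1/16}
\end{equation}
to \eqref{eq:slab}.

For large $R$, the sum of \eqref{eq:middle}, \eqref{eq:ends} and all negligible terms is below $\delta/2$. This is the desired contradiction.
\end{proof}

\section{Further questions}\label{sec:questions}
Our argument gives no numerical value for $\nu_0$ and says nothing about large $\nu$. We do not know whether the set of $\nu$ without strong solutions is an interval. We have worked only on the line, where the scaling relation \eqref{eq:scaling} is exact. Finally, \eqref{eq:indep} holds for every $h\in\X$, but we have identified limit points of the scheme with solutions of \eqref{eq:SBE} only for stationary data.

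\appendix
\section{The KPZ equation}\label{app:KPZ}
\begin{itemize}
\item[(K1)] By \cite{AJRS}, there is a continuous, positive, totally positive random kernel $Z$ with
\begin{equation}\label{eq:CH}
\K^\eta_th(x)=4\eta\log\int Z(x,y)e^{h(y)/4\eta}dy .
\end{equation}
Let $\mathsf g_t$ be the heat kernel of $\eta\Delta$. For fixed $\eta$, all positive and negative moments of $Z(x,y)/\mathsf g_t(x-y)$ are bounded uniformly in $x$, $y$ and $t\le1$. So are the moments of its supremum and infimum over unit squares. Hence $\K^\eta_t$ preserves $\X$, and $\|\K^\eta_th\|\le\mathsf C(1+\|h\|)^2$ where $\mathsf C$ has all moments. By H\"older's and Jensen's inequalities, the density of the polymer measure $p^x_B$ satisfies
\begin{equation}\label{eq:density}
\|p^x_B(y)\|_{L^r(\PP)}\le C_{r,\eta}\,\mathsf g_t(x-y)e^{C_{r,\eta}|x-y|}\qquad(r<\infty,\ t\le1).
\end{equation}
\item[(K2)] Consider a height function on $\varepsilon\mathbb Z$ with i.i.d.\ symmetric increments $\pm\sqrt{2\varepsilon}$. Let local minima flip up at rate $\eta\varepsilon^{-2}$, and let local maxima flip down at rate $\eta\varepsilon^{-2}+2^{-1/2}\varepsilon^{-3/2}$. Center it by its mean, which does not depend on $\eta$. As $\varepsilon\to0$, it converges to $\K^\eta_tB$, jointly with the initial data and with bounded second moments \cite{BG,BQS}. Reversing this Markov chain exchanges the two rates. Consequently, with $\hat\K^\eta_th=-\K^\eta_t(-h)$, the pairs $(B,\K^\eta_tB)$ and $(\hat\K^\eta_tB,B)$ have the same law modulo a common constant.
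\item[(K3)] As $\eta\to0$, the pair $(B,\K^\eta_tB)$ converges in law to $(B,\fh_tB)$ \cite{QS,Vir,Wu}.
\item[(K4)] The kernel $Z$ is associated, since it is a limit of increasing functions of independent variables \cite{AKQ}.
\item[(K5)] The process $\nabla\K^\eta_tB$ is a stationary energy solution of the Burgers equation \cite{GP18}. For $N''>N'$, the integral of $F_{N''}-F_{N'}$ over a time $s$ is a forward plus a backward martingale increment, each of variance at most $C(\phi)s/(\eta N')$.
\end{itemize}

\section{The directed landscape}\label{app:DL}
The law of $\cL$ is invariant under reversing time and exchanging the endpoints. By \cite[Corollary 10.7]{DOV}, for $0\le s<t\le1$,
\begin{equation}\label{eq:shape}
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\mathsf C\log^2(2+|x|+|y|),\qquad\PP(\mathsf C>m)\le Ce^{-cm^{3/2}}.
\end{equation}
We always use this on the event $\mathsf C\le R^{1/2}$. The next two lemmas are standard consequences of known results.

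\begin{lemma}\label{lem:horizon}
Let $f\in\HH\cup\TT$ and $t\in(0,1]$, and put $\theta=R^3/t$. There are processes $B^\pm$, with the increments of $B(x)\pm\theta x$ in law, that satisfy the following.
\begin{itemize}
\item $B^+-B^-$ is nondecreasing. For each $x$, the increments of $B^+$ to the left of $x$ are independent of the increments of $B^-$ to the right of $x$.
\item Outside an event of probability $O(R^{-k})$ for every $k$, both $B^+-\fh_tf$ and $\fh_tf-B^-$ are nondecreasing on $[-R^2,R^2]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $B_0^-$ and $\tilde B$ be independent Brownian motions of variance $2|x|$, with drifts $-\theta$ and $\theta$. Put
\[
B_0^+(x)=B_0^-(x)+\sup_{y\le x}\big(\tilde B(y)-B_0^-(y)\big).
\]
By \cite{BSS}, $B_0^+$ has Brownian increments with drift $\theta$, and the joint law of the increments of $(B_0^-,B_0^+)$ is invariant under $\fh_t$. The first bullet point is visible from the formula. It therefore holds for $B^\pm=\fh_tB^\pm_0$.

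Consider endpoints in $[-R^2,R^2]$. By \eqref{eq:shape} and Brownian tail bounds, with the stated probability the maximizers for $f$ lie in $[-2R^2,2R^2]$. Those for $B_0^+$ lie to the right of $R^3/4$, and those for $B_0^-$ lie to the left of $-R^3/4$. The second bullet point now follows from the quadrangle inequality
\[
\cL(x,0;y,t)+\cL(x',0;y',t)\ge\cL(x,0;y',t)+\cL(x',0;y,t)\qquad(x\le x',\ y\le y').\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mixing}
Let $I,I'$ be compact intervals at distance $d\ge1$. Let $U$ and $U'$ be continuous functions of $\cL(\cdot,0;\cdot,1)$ restricted to $I^2$ and $I'^2$, respectively, bounded by $1$. Then $|\Cov(U,U')|\le C_kd^{-k}$ for every $k$.
\end{lemma}
\begin{proof}
Exponential last passage percolation converges to $\cL$, together with its geodesics \cite{DV}. In that model, passage times over paths confined to opposite sides of the midline between $I$ and $I'$ are independent. By the ordering of geodesics, they equal the unconfined passage times unless one of the two innermost vertical geodesics moves a distance $d/2$. In the limit, this has probability at most $Ce^{-cd^3}$ \cite[Proposition 12.3]{DOV}.
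\end{proof}

\section{Uniqueness in law}\label{app:law}
We recall the argument of \cite{GPP}, which goes back to \cite{LY}. It is used only to pass from the failure of pathwise uniqueness to the absence of strong solutions.

Let $\mathscr C$ be the polynomials in finitely many variables $u(\phi)$. On $\mathscr C$ the generator of \eqref{eq:SBE} is $\mathscr G=\mathscr S+\mathscr A_++\mathscr A_-$. Here $-\mathscr S$ multiplies chaos kernels by $\nu\sum_i|k_i|^{3/2}$, the operator $\mathscr A_+$ raises the chaos order by one, and $\mathscr A_-=-\mathscr A_+^*$. For $\lambda>0$ define $H_{\pm1}$ by $\|f\|_{\pm1}^2=\langle f,(\lambda-\mathscr S)^{\pm1}f\rangle$. The identity
\[
\int\frac{dq}{|q|^{3/2}+|k-q|^{3/2}}=C|k|^{-1/2}
\]
gives $\|\mathscr A_\pm f\|_{-1}\le Cm\|f\|_1$ on the $m$-th chaos.

Suppose $v\in H_1$ annihilates $(\lambda-\mathscr G)\mathscr C$. Test against its projection $v_{\le m}$ onto the first $m$ chaoses. Antisymmetry leaves
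\[
\|v_{\le m}\|_1^2\le Cm\|v_m\|_1\|v_{m+1}\|_1 .
\]
Since $\sum_m\|v_m\|_1\|v_{m+1}\|_1<\infty$, the right side tends to $0$ along a subsequence. So $v=0$, and $(\lambda-\mathscr G)\mathscr C$ is dense in $H_{-1}$.

For an energy solution, the It\^o trick extends $f\mapsto\int_0^tf(u_s)ds$ continuously to $H_{-1}$. Moreover $f(u_t)-\int_0^t\mathscr Gf(u_s)ds$ is a martingale for $f\in\mathscr C$; see \cite{GP20}. Given $\psi\in\mathscr C$, choose $f_j\in\mathscr C$ with $(\lambda-\mathscr G)f_j\to\psi$ in $H_{-1}$. Then $f_j$ converges in $H_1$ to some $f$, and
\[
\E\Big[\int_0^\infty e^{-\lambda t}\psi(u_{s+t})\,dt\,\Big|\,\mathcal F_s\Big]=f(u_s).
\]
Thus $u$ is a Markov process whose resolvent does not depend on the solution.

\end{document}
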